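# The Baldwin–Lachlan Characterization in Continuous Logic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a complete countable continuous theory with non-compact models is inseparably categorical if and only if it is $\omega$-stable and has no Vaughtian pairs in imaginary sorts. Hanson proved such a characterization for theories with a minimal imaginary, a hypothesis which fails for Hilbert space, and showed that the home sort alone does not suffice. We remove the hypothesis. Moreover, only one imaginary sort has to be checked, and $\omega$-stability only has to be assumed for one non-compact definable set.

## 1. Introduction

By the theorem of Baldwin and Lachlan [1], a countable discrete theory is uncountably categorical exactly when it is $\omega$-stable and has no Vaughtian pairs. In continuous logic, Morley's theorem is due to Ben Yaacov [2] and to Shelah and Usvyatsov [15]. Noquez [12] showed that an inseparably categorical theory has no Vaughtian pairs.

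Hanson [10, §5.4.2] found an $\omega$-stable theory with no Vaughtian pairs in the home sort which is not inseparably categorical. He also proved a partial converse [10, §5.2.1]. If $T$ has a prime model with an approximately minimal imaginary definable over it, then $T$ is inseparably categorical if and only if it is dictionaric and $T^{\mathrm{eq}}$ has no Vaughtian pairs. This leads to characterizations for ultrametric theories and for theories with a locally compact model. It does not reach theories which, like Hilbert space, interpret no strongly minimal set. We know of no later work removing the hypothesis, and here we remove it.

> **Theorem.** A complete countable theory $T$ with non-compact models is inseparably categorical if and only if $T$ is $\omega$-stable and $T^{\mathrm{eq}}$ has no Vaughtian pairs.

The full statement, with two refinements, is Theorem 7.3. We do not determine the number of separable models.

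### 1.1. Overview

The main task is to turn two orthogonal types into a Vaughtian pair. In discrete logic any strongly minimal set supplies one. We have to construct a definable set instead, and there are three obstacles.

- The home sort may contain no suitable set. Section 4 introduces a convex imaginary sort $K$ in which canonical bases act as projections. Iterating these projections produces types which have no non-algebraic extension orthogonal to a given type $q$.
- To control the types near these, we need orthogonality to $q$ to survive ultraproducts. Section 5 finds types $q$ for which it does. The natural argument would use that ultraproducts of beautiful pairs are beautiful, which requires the failure of the finite cover property [13, 11]. Section 3 proves a substitute that needs only stability.
- The resulting set of types is not closed. Section 6 extracts a definable subset of it, using Hanson's theorem that small type spaces are dictionaric.

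Section 7 deduces the characterization.

## 2. Preliminaries

### 2.1. Conventions

Throughout, $T$ is a complete theory in a countable one-sorted language, with non-compact models of diameter at most $1$. We follow [6] and [10].

Formulas are closed under uniform limits and may have countably many variables. Imaginary sorts are built by countable products, quotients by definable pseudo-metrics, and definable subsets. Tuples are countable and may be imaginary, and $c\in M$ means $c\in M^{\mathrm{eq}}$. Models are small elementary submodels of a monster model $\mathfrak C$. The type of a separable model is the type of a dense sequence in it.

Topological terms applied to a type space $S_I(A)$ refer to the logic topology unless we say "metrically". We write $X^{<\varepsilon}$ for the set of types at distance less than $\varepsilon$ from $X$. A closed set $D\subseteq S_I(A)$ is *definable* if $d(\cdot,D)$ is continuous.

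A definable set is *$\omega$-stable* if its types over any countable set containing its parameters form a metrically separable space. The theory is $\omega$-stable if the home sort is, and then so is every imaginary sort.

**Definition 2.1.** A *Vaughtian pair* for a non-compact definable set $D$ is a proper elementary pair $N\prec N'$ such that $D$ is definable over $N$ and $D(N)=D(N')$.

**Fact 2.2** ([2, Thm. 5.2], [12, Thm. 13], [10, §3]). *If $T$ is categorical in some uncountable density character, then $T$ is $\omega$-stable and $T^{\mathrm{eq}}$ has no Vaughtian pairs.*

**Fact 2.3** ([10, §4.3]). *A metrically separable type space is dictionaric, that is, each of its points has a basis of definable neighborhoods.*

### 2.2. Basic Facts about Stability

From here until Section 7.2, $T$ is $\omega$-stable. We use the forking calculus of [6, 7] freely, and write $a\downarrow_AB$ for independence. A stationary type $p$ is *based on* $M$ if its global non-forking extension is definable over $M$. The restriction of that extension to $B$ is $p|B$. We use local character in the form that no tuple forks at every step of an increasing chain of length $\omega_1$.

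We also use two standard facts.

**(S)** For every formula $\psi(x,y)$ and $\delta>0$ there is $k$ such that, for every infinite indiscernible sequence $(a_j)$ and every $y$, all but at most $k$ of the numbers $\psi(a_j,y)$ are within $\delta$ of their limit. For a Morley sequence in $p$, the limit is the value at $y$ of the $\psi$-definition of $p$.

**(F)** For any model $M$, including $\mathfrak C$, every non-empty subset of $S_1(M)$ has non-empty relatively open subsets of arbitrarily small diameter. Otherwise the usual binary tree gives continuum many uniformly separated types over a countable set; see [3].

Two types over a model are *weakly orthogonal* if any realizations of them are independent over it. Stationary types $p,q$ are *orthogonal*, written $p\perp q$, if realizations of $p|B$ and $q|B$ are independent over $B$ whenever $B$ contains a model on which both are based. The following are immediate from the forking calculus.

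**(O1)** If $p\not\perp q$ are based on a separable model $M$, then $p|M'$ and $q|M'$ fail to be weakly orthogonal for some separable $M'\succeq M$. The same then holds for any model containing an $M$-conjugate of $M'$, and so for any $\aleph_1$-saturated model containing $M$.

**(O2)** Let $q$ be based on $M$, and let $\operatorname{tp}(b/M)\perp q$. If $\operatorname{tp}(c/Mb)$ is stationary and orthogonal to $q$, then $\operatorname{tp}(bc/M)\perp q$. This applies in particular to $c\in\operatorname{dcl}(Mb)$.

**(O3)** A metric limit of types weakly orthogonal to a given type is weakly orthogonal to it. Hence a metric limit of global types orthogonal to $q$ is orthogonal to $q$.

We call $T$ *unidimensional* if no two non-algebraic stationary types, in any imaginary sorts, are orthogonal.

Ultraproducts are taken along a fixed non-principal ultrafilter $\mathcal U$ on $\omega$, so they are $\aleph_1$-saturated. If all factors contain $A$, we embed the ultraproduct in $\mathfrak C$ over $A$. If $p$ is based on $A$ and $a_i\models p|B_i$, then $[a_i]\models p|\prod_{\mathcal U}B_i$, by Łoś's theorem and the definability of $p$.

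## 3. Orthogonality

This section uses only stability. The first three results are variants of familiar domination arguments [14, Ch. V], arranged so as to need no prime models.

**Lemma 3.1.** *Let $A\preceq C$ be separable models, and let $q$ be based on $A$. Suppose that $b\downarrow_AC$ and $\operatorname{tp}(c/C)\perp q$. Then there is a separable model $A'\succeq A$ with $A'\downarrow_ACc$ and $\operatorname{tp}(b/A')\perp q$.*

*Proof.* Call a separable model $A'\succeq A$ *good* if $A'b\downarrow_AC$ and $c\downarrow_CA'$. These conditions imply $A'\downarrow_ACc$. The model $A$ is good, and so is the closure of the union of a countable chain of good models. By local character, there is a good $A'$ such that $b\downarrow_{A'}A''$ for every good $A''\succeq A'$.

Suppose that $\operatorname{tp}(b/A')\not\perp q$. By (O1) there are a separable $A_1\succeq A'$ and $e\models q|A_1$ with $A_1\downarrow_{A'}b$ and $e\not\downarrow_{A_1}b$. Move $A_1e$ over $A'b$ so that $A_1e\downarrow_{A'b}Cc$.

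Then $A_1\downarrow_{A'}bCc$, so $c\downarrow_CA_1$. Also $A_1eb\downarrow_AC$, so $e\models q|A_1C$. Since $\operatorname{tp}(c/C)\perp q$, we get $c\downarrow_{CA_1}e$, and hence $c\downarrow_CA_1e$.

A separable model $A''\supseteq A_1e$ with $A''\downarrow_{A_1e}bCc$ is therefore good. But $b\not\downarrow_{A'}A''$, a contradiction. ∎

We mostly use the case $C=A$, in which the hypothesis on $b$ is vacuous. We then say that we apply the lemma *over $A$*.

**Corollary 3.2.** *Let $A\preceq C$ be separable models, let $p$ be based on $A$, and let $a\models p|A$. If $\operatorname{tp}(a/C)\perp p$ and $N\downarrow_AC$, then $a\downarrow_AN$.*

*Proof.* Let $b$ be a finite tuple from $N$. Lemma 3.1 gives $A'\downarrow_ACa$ with $\operatorname{tp}(b/A')\perp p$. As $a\models p|A'$, we have $a\downarrow_{A'}b$, and so $a\downarrow_Ab$. ∎

**Corollary 3.3.** *Let $q$ be based on a separable model $A$, and let $\operatorname{tp}(c/A)\perp q$. There are separable models $A\preceq N\preceq N'$ such that $c\in N'$, $c\downarrow_AN$, and $\operatorname{tp}(N'/N)\perp q$.*

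*Proof.* Put $N_0=A$ and $c_0=c$. Given $\operatorname{tp}(c_k/N_k)\perp q$, let $c_{k+1}$ be a dense sequence in a separable model containing $N_kc_k$. Lemma 3.1 over $N_k$ gives $N_{k+1}\succeq N_k$ with $c_k\downarrow_{N_k}N_{k+1}$ and $\operatorname{tp}(c_{k+1}/N_{k+1})\perp q$.

Let $N$ and $N'$ be the closures of $\bigcup_kN_k$ and $\bigcup_{k\ge1}c_k$. Since $c_k\in\operatorname{dcl}(c_l)$ for $l\ge k$, we have $c_k\downarrow_{N_k}N$. So every $\operatorname{tp}(c_k/N)$ is orthogonal to $q$, and hence so is $\operatorname{tp}(N'/N)$. ∎

The next proposition gives a limited amount of saturation over a large submodel.

**Proposition 3.4.** *Let $p$ and $s$ be based on a separable model $A$, and suppose that every type orthogonal to $s$ is orthogonal to $p$. Let $A\preceq N\preceq L$, where $L$ is $\aleph_1$-saturated and realizes $s|NB$ for every countable $B\subseteq L$.*

*Then for every $a\models p|N$ and every tuple $b\in L$, there is $a^*\in L$ with $a^*\models p|N$ and $a^*\equiv_{Ab}a$.*

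*Proof.* Call a complete type *admissible* if its domain is a separable elementary submodel of $L$ containing $Ab$, and it is consistent with $\operatorname{tp}(a/Ab)\cup p|N$. By compactness and local character, there is an admissible $t_0\in S(C_0)$ with no admissible forking extension. Thus:

$(*)$ Every realization of $t_0\cup p|N$ is independent from $L$ over $C_0$.

Fix such a realization $a_0$. By an $\omega$-chain construction, choose separable models $A_1$ and $C$ with $A\preceq A_1\preceq N$, with $C_0A_1\subseteq C\preceq L$, and with $C\downarrow_{A_1}N$. Let $t=\operatorname{tp}(a_0/C)$.

*Claim:* $t\perp s$.

*Proof of claim.* Otherwise (O1) gives a separable $C'$ with $C\preceq C'\preceq L$ over which $t|C'$ and $s|C'$ are not weakly orthogonal. Take $e\in L$ realizing $s|NC'$. Choose $a'\models t|C'$ with $a'\not\downarrow_{C'}e$ and $a'\downarrow_{C'e}N$.

Then $a'e\downarrow_{C'}N$, so $a'$ realizes $t|C'N=\operatorname{tp}(a_0/C'N)$. In particular it realizes $t_0\cup p|N$. Since $a'$ forks with $e\in L$, this contradicts $(*)$. ∎ (claim)

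It follows that $t\perp p$. Let $a^*\in L$ realize $t$. Then $a^*\equiv_{Ab}a$ and $a^*\models p|A_1$. Corollary 3.2 gives $a^*\downarrow_{A_1}N$. ∎

## 4. The Convex Sort

Let $x$ be a variable of the home sort. Fix $[0,1]$-valued formulas $\varphi_k(x,z_k)$ for $k\ge1$, with disjoint finite tuples $z_k$. Choose them to include $d(x,z)$ and to be uniformly dense among all such formulas, up to renaming the parameter variables. Put

$$\Phi(x,y)=\sum_{k\ge1}2^{-k}\,d(u_k,v_k)\,\varphi_k(x,z_k),\qquad y=(u_k,v_k,z_k)_{k\ge1}.$$

Taking $u_j=v_j$ for all $j\ne k$ recovers a non-zero multiple of $\varphi_k$ from $\Phi$. Write $\hat a$ for the function $\Phi(a,\cdot)$. The map $a\mapsto\hat a$ is injective.

**Definition 4.1.** The *convex sort* $K$ is the closed convex hull of $\{\hat a:a\in\mathfrak C\}$ in the supremum norm.

That $K$ is an imaginary sort rests on a case of the Vapnik–Chervonenkis theorem (compare [4]), which we prove directly.

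**Lemma 4.2.** *For every $\varepsilon>0$ there is $n$ such that every convex combination of functions $\hat a$ is within $\varepsilon$ of an average of $n$ of them.*

*Proof.* Let $k$ be given by (S) for $\Phi$ and some $\delta>0$. Call $a_1,\dots,a_m$ a *block* if, for every $y$, all but at most $k$ of the numbers $\Phi(a_j,y)$ are at distance less than $2\delta$ from a single point of $[0,1]$.

Failing to be a block is a closed condition, and finite subsequences of infinite indiscernible sequences are blocks. By Ramsey's theorem and compactness, for each $m$ there is $R$ such that every sequence of length $R$ has a subsequence of length $m$ which is a block. So any $a_1,\dots,a_n$ splits into blocks of length $m$ and fewer than $R$ further terms.

Let $\sigma_j$ be independent uniform signs. On a block, $\|\sum\sigma_j\hat a_j\|\le|\sum\sigma_j|+2\delta m+k$. Hence

$$\frac1n\,\mathbb E\Big\|\sum_{j\le n}\sigma_j\hat a_j\Big\|\le m^{-1/2}+2\delta+\frac km+\frac Rn .$$

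Given a convex combination $f$, draw the $a_j$ independently according to its weights. Symmetrization bounds $\mathbb E\|f-\frac1n\sum\hat a_j\|$ by twice the right-hand side. This is less than $\varepsilon$ for suitable $\delta$, $m$, $n$, chosen in that order. ∎

For each $l$, let $g_l$ be an average of functions $\hat x$ in fresh variables, with enough terms to approximate every element of $K$ within $2^{-l}$. Put $h_0=g_0$ and

$$h_{l+1}=h_l+\frac{2^{1-l}}{\max\{2^{1-l},\|g_{l+1}-h_l\|\}}\,(g_{l+1}-h_l).$$

The $h_l$ converge uniformly to a formula whose instances lie in $K$. Every $f\in K$ is such an instance, because $\|g_l-f\|\le2^{-l}$ for all $l$ forces $h_l=g_l$ for all $l$.

So $K$ is the imaginary sort of canonical parameters of this formula. Its metric is the supremum norm, evaluation $(f,y)\mapsto f(y)$ is a formula, and $K(N)$ consists of the $N$-definable members of $K$.

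For $f\in K$ and a model $N$, let $P_Nf$ be the definition of $\operatorname{tp}(f/N)$ for the evaluation formula. It is the unique $N$-definable function agreeing with $f$ on tuples from $N$. By (S), it is the uniform limit of the averages of a Morley sequence in $\operatorname{tp}(f/N)$. Hence $P_Nf\in K(N)$. (Definitions of types appear as limits of convex combinations in [5], and as Hilbert space projections in [8].) We will use two properties.

**(P1)** $P_N$ is $1$-Lipschitz and fixes $K(N)$ pointwise. Hence $\|f-P_Nf\|\le2\,d(f,K(N))$.

**(P2)** If $f\downarrow_NB$, then $f$ and $P_Nf$ agree on tuples from $NB$. In particular, $P_{N'}f=P_Nf$ if $N'\succeq N$ and $f\downarrow_NN'$.

## 5. Tame Types

For $p=\operatorname{tp}(a/M)$ and $r=\operatorname{tp}(b/M)$ in $S_1(M)$, let

$$\rho(p,r)=\sup_{y\in M}|\Phi(a,y)-\Phi(b,y)|=\|P_M\hat a-P_M\hat b\|.$$

This does not change when we pass to non-forking extensions. A $\rho$-Cauchy sequence converges uniformly on the instances of each $\varphi_k$. So $\rho$ is a complete metric whose topology refines the logic topology, and $p\mapsto d(p,M)$ is $\rho$-continuous.

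**Definition 5.1.** A type $p\in S_1(M)$ is *tame over $M$* if the identity map from $(S_1(M),\rho)$ to $(S_1(M),d)$ is continuous at $p$. A stationary type is *tame* if its global non-forking extension is tame over $\mathfrak C$.

The generic type of a strongly minimal set is tame. The generic type of the plane over an algebraically closed field is not, since it is a $\rho$-limit of generic types of curves.

**Lemma 5.2.** *Over every model $M$, including $\mathfrak C$, there is a non-algebraic type which is tame over $M$.*

*Proof.* By (F), the union of the $\rho$-open sets of $d$-diameter at most $1/n$ is $\rho$-dense. By the Baire category theorem, the types which are tame over $M$ are $\rho$-dense. The non-realized types form a non-empty $\rho$-open set. ∎

**Proposition 5.3.** *Let $A$ be a separable model, let $p\in S_1(A)$, and let $N_i\succeq A$ and $N=\prod_{\mathcal U}N_i$. Assume either that $p$ is tame, or that all $N_i$ equal one model $M$ and $p|M$ is tame over $M$.*

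1. *If $[a_i]\models p|N$, then $\lim_{\mathcal U}d(\operatorname{tp}(a_i/N_i),\,p|N_i)=0$.*
2. *Let $a\models p$, let $e\in\operatorname{acl}(Aa)$, and let $q=\operatorname{tp}(e/A)$. Let the $b_i$ lie in a fixed sort. If each $\operatorname{tp}(b_i/N_i)$ is weakly orthogonal to $q|N_i$, then $\operatorname{tp}([b_i]/N)\perp q$.*

*Proof.* (1) We have $\lim_{\mathcal U}\rho(\operatorname{tp}(a_i/N_i),p|N_i)=0$, since otherwise witnesses $y_i\in N_i$ would show that $[a_i]\not\models p|N$. Now apply tameness, in the first case to the global non-forking extensions.

(2) Let $L_i\succeq N_i$ be $|N_i|^+$-saturated and contain $b_i$. Put $L=\prod_{\mathcal U}L_i$ and $b=[b_i]$. Realizing $p$ coordinatewise shows that $L$ realizes $p|NB$ for every countable $B\subseteq L$.

Suppose that $\operatorname{tp}(b/N)\not\perp q$. By (O1), there are $e'\models q|N$ and a finite tuple $n\in N$ such that $e'\not\models q|Abn$. Choose $a'$ with $a'e'\equiv_Aae$ and $a'\downarrow_{Ae'}N$. Then $a'\models p|N$.

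Proposition 3.4, with $s=p$, gives $a^*\in L$ realizing $p|N$ with $a^*\equiv_{Abn}a'$. Choose $e^*$ with $a^*e^*\equiv_{Abn}a'e'$. Then $e^*\not\models q|Abn$.

By (1) and the saturation of $L_i$, we can write $a^*=[a_i]$ with $a_i\models p|N_i$. Let $(e^k)_{k<\omega}$ be dense among the conjugates of $e$ over $Aa$. Choose $e_i^k\in L_i$ with $a_i(e_i^k)_k\equiv_Aa(e^k)_k$.

Each $e_i^k$ is algebraic over $Aa_i$, so it realizes $q|N_i$. By hypothesis it realizes $q|N_ib_i$. Hence each $[e_i^k]$ realizes $q|Nb$.

Moreover $a^*([e_i^k])_k\equiv_Aa(e^k)_k$, so $e^*$ is a metric limit of the elements $[e_i^k]$. Therefore $e^*\models q|Nb$, a contradiction. ∎

## 6. Vaughtian Pairs

### 6.1. Definable Subsets of Locatable Sets

Following [10, §5.4.2], a set of types $Z$ is *locatable* if it is contained in the interior of $Z^{<\varepsilon}$ for every $\varepsilon>0$.

**Lemma 6.1.** *Let $A$ be separable, and let $Z\subseteq S_I(A)$ be locatable and metrically closed. Then every $t\in Z$ lies in a definable set $D\subseteq Z$.*

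*Proof.* We construct definable sets $D_n$ with $t\in D_n\subseteq Z^{<2^{-n}}$, such that $D_n$ and $D_{n+1}$ are at Hausdorff distance at most $2^{-n}$. Fact 2.3 gives $D_0$.

Given $D_n$, choose for each $r\in D_n$ a type $z_r\in Z$ with $d(r,z_r)<2^{-n}$, taking $z_t=t$. By Fact 2.3, $z_r$ has a definable neighborhood $E_r$ inside the open set

$$D_n^{<2^{-n}}\cap\operatorname{int}Z^{<2^{-n-1}}.$$

The open sets $E_r^{<2^{-n}}$ cover $D_n$. Take a finite subcover which includes the one for $r=t$, and let $D_{n+1}$ be the union of the corresponding sets $E_r$.

The type space is metrically complete, so the $D_n$ have a metrically closed Hausdorff limit $D$. The function $d(\cdot,D)$ is the uniform limit of the continuous functions $d(\cdot,D_n)$. Thus $D$ is definable, and $t\in D\subseteq Z$. ∎

**Remark 6.2.** Metric closedness is needed. Take as home sort the square of the unit ball of real Hilbert space, and let $M$ be a separable model. Let $X\subseteq S_1(M)$ consist of the realized types and the types of pairs which are linearly independent modulo $M$. Then $X$ is metrically dense, hence locatable, but $X(M)=X(M\oplus\mathbb R)$. So an inseparably categorical theory can have a locatable Vaughtian pair, a point left open in [10, §5.4.2].

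### 6.2. Reductions

Fix a separable model $A$ and a type $q$ based on $A$.

**Definition 6.3.** A *reduction* of $t\in S_K(A)$ is a pair $(f,N)$ such that $f\models t$, the model $N\succeq A$ is separable, and $\operatorname{tp}(f/N)\perp q$. Its *size* is $\|f-P_Nf\|$, and we write $t\leadsto\operatorname{tp}(P_Nf/A)$.

Let $\theta(t)$ be the supremum of the sizes of the reductions of $t$, and put

$$Z_q=\{t\in S_K(A):\theta(t)=0\}.$$

Thus $t\in Z_q$ says that $f\in N$ for every reduction $(f,N)$ of $t$. Note also that $t\leadsto t'$ implies $d(t,t')\le\theta(t)$.

**Lemma 6.4.**

1. *The function $\theta$ is $2$-Lipschitz. In particular, $Z_q$ is metrically closed.*
2. *The relation $\leadsto$ is transitive.*
3. *For $\varepsilon>0$, there is no infinite chain $t_0\leadsto t_1\leadsto\cdots$ in which each step is given by a reduction of size greater than $\varepsilon$.*

*Proof.* (1) Let $(f,N)$ be a reduction of $t$, and choose $f'\models t'$ with $\|f-f'\|=d(t,t')$. Lemma 3.1 over $N$ gives $N'\succeq N$ with $f\downarrow_NN'$ and $\operatorname{tp}(f'/N')\perp q$. By (P1) and (P2),

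$$\|f'-P_{N'}f'\|\ge\|f-P_Nf\|-2\,d(t,t').$$

(2) Suppose that $t\leadsto t'\leadsto t''$. After conjugating over $A$, this is witnessed by reductions $(f,N)$ and $(g,N')$ with $g=P_Nf$. Lemma 3.1 over $N'$ gives $N''\succeq N'$ with $g\downarrow_{N'}N''$ and $\operatorname{tp}(N/N'')\perp q$.

Move $f$ over $N$ so that $f\downarrow_NN''$. By (O2), $\operatorname{tp}(f/N'')\perp q$. By (P2), $f$ and $g$ agree on $N''$. So $P_{N''}f=P_{N''}g=P_{N'}g$, which realizes $t''$.

(3) Suppose there is such a chain. Fix $n$ and $g_n\models t_n$. We choose $g_k\models t_k$ and tuples $y_k,y_k'$ for $k=n-1,\dots,0$, in that order.

At stage $k$, take a reduction $(g_k,N)$ of size greater than $\varepsilon$ with $P_Ng_k=g_{k+1}$. Let $M\succeq N$ be a model containing everything chosen at earlier stages. Move $g_k$ over $N$ so that $g_k\downarrow_NM$. Then $g_k$ and $g_{k+1}$ agree on $M$.

Choose $y_k$ with $|g_k(y_k)-g_{k+1}(y_k)|>\varepsilon$. Then choose $y_k'\equiv_My_k$ with $y_k'\downarrow_Mg_k$. For $j>k$ we have $g_j(y_k')=g_j(y_k)$. By (P2) we also have

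$$g_k(y_k')=g_{k+1}(y_k')=g_{k+1}(y_k).$$

The functions $g_j$ with $j<k$, chosen later, agree with $g_k$ at $y_k$ and $y_k'$. Therefore $|g_j(y_k)-g_j(y_k')|$ is $0$ for $j>k$ and exceeds $\varepsilon$ for $j\le k$. As $n$ is arbitrary, this contradicts stability. ∎

**Proposition 6.5.**

1. *For every $t\in S_K(A)$ we have $d(t,Z_q)\le\theta(t)$.*
2. *If some tame type $p\in S_1(A)$ is non-orthogonal to $q$, then $Z_q$ contains a non-algebraic type.*

*Proof.* (1) Starting from $t_0=t$, choose $t_k\leadsto t_{k+1}$ by a reduction of size at least $\theta(t_k)/2$. By Lemma 6.4(3), $\liminf_k\theta(t_k)=0$. By transitivity, $d(t_k,t_l)\le\theta(t_k)$ for $l>k$.

So $(t_k)$ converges metrically to a type $t^*$ with $d(t,t^*)\le\theta(t)$. By Lemma 6.4(1), $t^*\in Z_q$.

(2) Apply this construction to $t=\operatorname{tp}(\hat a/A)$, where $a\models p$. Suppose that $t^*$ is realized by some $g\in K(A)$. Since $t\leadsto t_k$, there are $a_k\models p$ and models $N_k\succeq A$ with $\operatorname{tp}(\hat a_k/N_k)\perp q$ and $\|P_{N_k}\hat a_k-g\|\to0$.

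Each $P_{N_k}\hat a_k$ agrees with $\hat a$ on $A$, so $g=P_A\hat a$. Let $r_k$ be the global non-forking extension of $\operatorname{tp}(a_k/N_k)$. Then $r_k\perp q$, because $a_k$ and $\hat a_k$ are interdefinable. Furthermore

$$\rho(r_k,p|\mathfrak C)=\|P_{N_k}\hat a_k-P_A\hat a\|\to0.$$

By tameness, $r_k\to p|\mathfrak C$ metrically. Then (O3) gives $p\perp q$, a contradiction. ∎

### 6.3. Constructing the Pair

A tame type may be non-orthogonal to every non-algebraic type, even when $T$ is not unidimensional. We first pass to a suitable piece of it.

**Lemma 6.6.** *Suppose that $T$ is not unidimensional. Then there are a separable model $A$, a tame type $\operatorname{tp}(a/A)\in S_1(A)$, and an imaginary $e\in\operatorname{acl}(Aa)$ with $e\notin A$, such that $\operatorname{tp}(e/A)$ is orthogonal to some non-algebraic type over $A$.*

*Proof.* Let $p$ be a non-algebraic tame type, given by Lemma 5.2. If $p$ is orthogonal to some non-algebraic type, choose $A$ on which both are based, and take $e=a\models p|A$.

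So assume that $p$ is non-orthogonal to every non-algebraic type. Choose non-algebraic $q_0\perp q_1$, and a separable model $A_0$ on which $p,q_0,q_1$ are based. Proposition 6.5 gives a non-algebraic $t\in Z_{q_0}\subseteq S_K(A_0)$. Since $t\not\perp p$, there are a separable $A\succeq A_0$ and realizations $f\models t|A$ and $a\models p|A$ which are dependent over $A$.

Let $\bar f=(f_j)_{j<\omega}$ be a Morley sequence in the strong type of $f$ over $Aa$. The canonical base of this strong type lies in $\operatorname{acl}(Aa)\cap\operatorname{dcl}(\bar f)$, and is not contained in $A$. Choose an element $e\notin A$ of it. By (O2), it suffices to show that $\operatorname{tp}(\bar f/A)\perp q_1$.

Let $B\succeq A$ be separable with $\bar f\downarrow_AB$, and let $c\models q_1|B$. Since $\operatorname{tp}(c/B)\perp q_0$, Lemma 3.1 over $B$ gives $B'\succeq B$ with $c\downarrow_BB'$ and $\operatorname{tp}(\bar f/B')\perp q_0$.

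Each $f_j$ realizes $t\in Z_{q_0}$, so $\bar f\subseteq B'$. Therefore $c\downarrow_B\bar f$. By (O1), this proves orthogonality. ∎

**Theorem 6.7.** *If $T$ is $\omega$-stable and not unidimensional, then some non-compact definable subset of $K$ has a Vaughtian pair.*

*Proof.* Take $A,a,e$ from Lemma 6.6. Put $q=\operatorname{tp}(e/A)$, and let $q'\perp q$ be a non-algebraic type over $A$. The tame type $\operatorname{tp}(a/A)$ is non-orthogonal to $q$. So $Z_q\subseteq S_K(A)$ contains a non-algebraic type, by Proposition 6.5.

*Claim:* $Z_q$ is locatable.

*Proof of claim.* The logic topology on $S_K(A)$ is metrizable. By Proposition 6.5(1), it therefore suffices to show that $\theta(t_i)\to0$ whenever $t_i\to t\in Z_q$ topologically.

If this fails, then after passing to a subsequence we have reductions $(f_i,N_i)$ of $t_i$ of size greater than a fixed $\varepsilon>0$. Put $f=[f_i]$ and $N=\prod_{\mathcal U}N_i$. Then $f\models t$, and $d(f,K(N))\ge\varepsilon/2$ by (P1). By Proposition 5.3(2), $\operatorname{tp}(f/N)\perp q$.

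Let $N^-\preceq N$ be a separable model containing $A$ on which $\operatorname{tp}(f/N)$ is based. Then $(f,N^-)$ is a reduction of $t$ with $f\notin N^-$. This contradicts $t\in Z_q$. ∎ (claim)

By Lemmas 6.1 and 6.4(1), there is an $A$-definable set $D\subseteq Z_q$ containing a non-algebraic type. In particular, $D$ is non-compact.

Apply Corollary 3.3 to a realization $c$ of $q'$. This gives separable models $A\preceq N\preceq N'$ with $\operatorname{tp}(N'/N)\perp q$, and with $c\in N'$ but $c\notin N$. If $f\in D(N')$, then $(f,N)$ is a reduction of a type in $Z_q$, so $f\in N$. Hence $D(N')=D(N)$. ∎

## 7. The Baldwin–Lachlan Characterization

### 7.1. Unidimensional Theories

The following is the analog of a classical fact, and we claim no novelty for the statement. We include a proof for the definition of unidimensionality used here.

**Proposition 7.1.** *If $T$ is $\omega$-stable and unidimensional, then every model $N^*$ of uncountable density character $\kappa$ is $\kappa$-saturated.*

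*Proof.* Let $\aleph_0\le\lambda<\kappa$, and consider a $1$-type over at most $\lambda$ elements of $N^*$. By local character, it extends to a type $r\in S_1(M)$ with no forking extension to $N^*$, where $M\preceq N^*$ has density character at most $\lambda$. This property persists when we enlarge $M$ inside $N^*$ and replace $r$ by its non-forking extension. If $r$ is algebraic, it is realized in $M$ and we are done. Suppose that it is not.

For some $\varepsilon>0$ there is an $\varepsilon$-separated set $X\subseteq N^*$ of size $\lambda^+$. Let $F\subseteq S_1(N^*)$ consist of the types all of whose neighborhoods contain $\lambda^+$ elements of $X$. This set is closed and non-empty, and contains no realized type.

By (F) and compactness, some $s\in F$ has closed neighborhoods $V_n$ with $\operatorname{diam}(V_n\cap F)\le1/n$. Enlarge $M$ so that $s$ is based on $M$ and all the $V_n$ are defined over $M$.

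Let $B\subseteq N^*$ be countable. The space $S_1(MB)$ has a base of size at most $\lambda$. So for all but at most $\lambda$ elements $e\in X$, every neighborhood of $\operatorname{tp}(e/MB)$ contains $\lambda^+$ elements of $X$. By compactness, each such type extends to a member of $F$. Choosing such an $e$ in $V_n$ gives

$$d(\operatorname{tp}(e/MB),\,s|MB)\le1/n .$$

Consequently, if $N$ and $L$ are the ultrapowers of $M$ and $N^*$, then $L$ realizes $s|NB$ for every countable $B\subseteq L$.

By Lemma 5.2, choose a non-algebraic $p\in S_1(M)$ which is tame over $M$. Fix a separable $A\preceq M$ on which $p,r,s$ are based. Every type orthogonal to $s$ is algebraic, so Proposition 3.4 gives a realization $[a_i]\in L$ of $p|N$.

By Proposition 5.3(1), $p$ is a metric limit of the types $\operatorname{tp}(a_i/M)$. These are weakly orthogonal to $r$, because $a_i\in N^*$. By (O3), so is $p$.

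Now apply Proposition 5.3(2) with $q=p|A$ and with all $b_i$ equal to one realization of $r$. Since $[b_i]\models r|N$, we get $r\perp p$. This contradicts unidimensionality. ∎

### 7.2. $\omega$-Stability from One Definable Set

We now drop the assumption that $T$ is $\omega$-stable. The next proposition is a continuous counterpart of a theorem of Erimbetov [9].

**Proposition 7.2.** *Let $D$ be a non-compact $\omega$-stable definable set in $T^{\mathrm{eq}}$. If $T$ is not $\omega$-stable, then $D$ has a Vaughtian pair.*

*Proof.* Name the parameters of $D$, and regard $D$ as a second sort. For some $\varepsilon>0$, there are uncountably many $1$-types over a countable set whose pairwise distances exceed $2\varepsilon$.

Fix countably many variables of each sort, with $x_0$ in the home sort. A *condition* is a finite conjunction of strict inequalities between formulas in finitely many of these variables, with parameters. Call it *large* if, for some countable $B$ containing its parameters, it has uncountably many realizations whose $x_0$-coordinates have types over $B$ at pairwise distances greater than $2\varepsilon$. We may always enlarge $B$. The empty condition is large.

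A large condition can be strengthened to a large condition which does any one of the following.

- It decides the value of a given formula up to a given $\delta>0$. This is the pigeonhole principle.
- It implies $\varphi<\alpha$ with a fresh variable in place of $z$, provided the original condition implies $\inf_z\varphi<\alpha$.
- It implies $d(x_0,m)>\varepsilon$, for a given parameter $m$. Indeed, once $m\in B$, at most one of the realizations violates this.
- It implies $d(w,m)<\delta$ for some parameter $m\in D$, where $\delta>0$ and the variable $w$ of sort $D$ are given.

For the last item, $\omega$-stability of $D$ gives $m\in D$ such that uncountably many of the realizations have a $w$-coordinate whose type over $B$ is at distance less than $\delta$ from $\operatorname{tp}(m/B)$. Move each of these realizations over $B$ so that its $w$-coordinate is at distance less than $\delta$ from $m$. The types of the $x_0$-coordinates over $B$ do not change.

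Build a sequence of successively stronger large conditions, together with a chain of separable models containing their parameters. Arrange by bookkeeping that all four tasks are carried out for all variables, for countable dense sets of formulas and of parameters from these models, and for all rational $\alpha$ and $\delta$. Let $N$ be the closure of the union of the chain.

By compactness, some tuple satisfies all the conditions with the inequalities made non-strict. By the Tarski–Vaught test, it is dense in a model $N'\succeq N$. The third task gives $N'\ne N$, and the fourth gives $D(N')=D(N)$. ∎

### 7.3. Main Theorem

**Theorem 7.3.** *Let $T$ be a complete countable theory with non-compact models, and let $\kappa$ be an uncountable cardinal. The following are equivalent.*

(a) *$T$ is $\kappa$-categorical.*

(b) *$T$ is $\omega$-stable and $T^{\mathrm{eq}}$ has no Vaughtian pairs.*

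(c) *Some non-compact definable set in $T^{\mathrm{eq}}$ is $\omega$-stable, and $T^{\mathrm{eq}}$ has no Vaughtian pairs.*

(d) *$T$ is $\omega$-stable, and no non-compact definable subset of the convex sort $K$ has a Vaughtian pair.*

(e) *$T$ is $\omega$-stable and unidimensional.*

*Proof.* Fact 2.2 gives (a)⇒(b). The implications (b)⇒(c) and (b)⇒(d) are immediate. Proposition 7.2 gives (c)⇒(b), and Theorem 6.7 gives (d)⇒(e).

Finally, (e) implies that every model of density character $\kappa$ is $\kappa$-saturated, by Proposition 7.1. Any two such models are isomorphic, by a back-and-forth along dense subsets. ∎

Strongly minimal sets are $\omega$-stable, and Hanson's hypotheses yield a strongly minimal imaginary [10, §5.1]. So (c)⇒(a) contains the converse direction of his theorem on imaginaries. By his counterexample, the home sort cannot replace $K$ in (d).

Baldwin and Lachlan also counted the countable models. Our argument produces no dimension function, and it leaves the corresponding problem open. Partial results are in [10, §5.3].

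**Question 7.4.** Does every inseparably categorical theory have a regular type? Does it have either $1$ or $\aleph_0$ separable models?
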